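\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Motion of an integer-valued crystal surface]{Motion of an integer-valued crystal surface by mean curvature and by surface diffusion in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we derive the macroscopic motion of the discrete Gaussian surface over a two-dimensional lattice at a fixed high temperature. If atoms evaporate, condense, and hop rapidly along the surface, the rescaled height converges to the solution of $\partial_tu=(1-\theta\Delta)\operatorname{div}\sigma'(\nabla u)$, where $\sigma$ is the surface tension. For $\theta=0$ this is motion by anisotropic mean curvature. If atoms only hop, the limit solves $\partial_tu=-\Delta\operatorname{div}\sigma'(\nabla u)$. Both results hold for all times and all data of finite energy. The obstacle is that the lattice of heights might pin the surface. We remove it by means of a small zeroth-order term and a maximum principle.
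\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problems and physical motivation}
Let $\Lambda=(\Z/N\Z)^2$. For lattice functions, $\nabla$ and $\Delta$ are the discrete gradient and Laplacian, $\la\cdot,\cdot\ra$ and $|\cdot|_p$ are the unnormalized inner product and $\ell^p$ norm, $|\cdot|=|\cdot|_2$, and a bar denotes the average over $\Lambda$. For $\beta>0$ and a surface $h\in\Z^\Lambda$ set
\[
H(h)=\frac\beta2|\nabla h|^2,\qquad \pi(h)=e^{-H(h)},\qquad r_x(h)=\frac{\pi(h-\delta_x)}{\pi(h)}=e^{-\beta(\Delta h)_x-2\beta}.
\]
Consider the Markov process $h(t)$ with generator
\begin{align}
LF(h)={}&\theta_N\sum_x\sum_{y\sim x}r_x(h)\,[F(h-\delta_x+\delta_y)-F(h)]\nonumber\\
&+\kappa_N\sum_x\big\{r_x(h)\,[F(h-\delta_x)-F(h)]+F(h+\delta_x)-F(h)\big\}.\label{gen}
\end{align}
The first line describes hopping with Arrhenius rates, and the second evaporation and condensation. On the unit torus $\T$ put $u_N(y,t)=N^{-1}h_{\lfloor Ny\rfloor}(t)$. We always assume
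\begin{enumerate}
\item[(H1)] $h(0)=h^0$ is deterministic, $\sup_NN^{-2}H(h^0)<\infty$, and $u_N(\cdot,0)\to u_0$ in $L^2(\T)$.
\end{enumerate}
The possible limits $u_0$ are exactly the functions in $W^{1,2}(\T)$. The rates satisfy one of the following:
\begin{enumerate}
\item[(H2)] $\kappa_N=N^2$, $\theta_N\ge N^{2+\gamma}$ for some $\gamma\in(0,2]$, and $N^{-4}\theta_N\to\theta\in[0,\infty)$; here we set $\kappa=1$;
\item[(H3)] $\kappa_N=0$ and $\theta_N=N^4$; here we set $\kappa=0$, $\theta=1$, $\gamma=2$.
\end{enumerate}
The surface tension is
\begin{equation}\label{sig}
\sigma(p)=-\lim_{n\to\infty}n^{-2}\log\sum e^{-H(h)},\qquad p\in\R^2,
\end{equation}
where the sum is over the integer-valued $h$ on an $n\times n$ square with boundary values $\lfloor p\cdot x\rfloor$. We ask whether $u_N$ converges to the solution of
\begin{align}
\partial_tu&=(\kappa-\theta\Delta)\operatorname{div}\sigma'(\nabla u)\quad\text{in }\T\times(0,T),\label{p1}\\
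u(\cdot,0)&=u_0\quad\text{on }\T.\label{p2}
\end{align}

Equation \eqref{p1} combines the two laws of Mullins \cite{M}. Exchange with a vapor moves a surface by its mean curvature, and diffusion along the surface moves it by the Laplacian of the curvature. The problem of obtaining such laws from lattice dynamics was formulated by Spohn \cite{Sp}. For Arrhenius hopping, the fourth-order equation was derived by physical arguments by Krug, Dobbs and Majaniemi \cite{KDM} and by Marzuola and Weare \cite{MW}. Evaporation and deposition were included, in a different scaling, in \cite{GLLM}. Katsevich \cite{K} surveys these nonrigorous derivations and names the discreteness of the heights as an obstacle to a proof.

For real-valued heights with a uniformly convex interaction, the second-order limit is due to Funaki and Spohn \cite{FS} and the fourth-order limit to Nishikawa \cite{N}; see also \cite{Sa}. For discrete surfaces over a two-dimensional base, the closest result we know is that of Laslier and Toninelli \cite{LT}, which concerns a special dynamics of lozenge tilings with nonlocal updates.

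The difficulty is specific to integer heights in more than one dimension. Curvature exerts a force of order $1/N$ per site, while the set $\Z^\Lambda$ is not invariant under small vertical translations. At low temperature the surface has facets, and new layers must be nucleated on them. At high temperature the equilibrium surface is delocalized \cite{FrS} and has a Gaussian scaling limit \cite{BPR}. What we need is a statement far from equilibrium: no surface of finite energy can resist a force of order $1/N$.

Our approach has an analog in the treatment by Liu and Xu \cite{LX} of the crystal surface equation $\partial_tu=\Delta(\Delta u)^{-3}$. They split it into a linear law for an exponential variable and a monotone second-order relation. They then add a small zeroth-order term, so that comparison with constants gives the bounds which the fourth-order equation lacks. The first half of this splitting is exact for \eqref{gen}:
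\[
Lh=-\mathcal K(r-\one),\qquad \mathcal K=\kappa_N-\theta_N\Delta.
\]
The monotone relation has to be recovered. We add to $H$ a zeroth-order term of size $\tau$ and sum over $h$. A maximum principle reduces the convexity of the resulting free energy to its behavior along constants, and we show that it is constant in that direction up to a high power of $\tau$.

\subsection{A priori estimates}
Put $D_xF(h)=F(h+\delta_x)-F(h)$. The measure $\pi$ is reversible, with Dirichlet form
\begin{equation}\label{dir}
\mathcal D(F,G)=-\sum_h\pi\,F\,LG=\sum_h\pi\,\la DF,\mathcal KDG\ra.
\end{equation}
Summing along a spanning tree, we see that the mass of $\pi$ on $\Z^\Lambda/\Z\one$ is at most $e^{cN^2}$. The letter $c$ stands for positive constants independent of $N$. On this quotient the total jump rate is $\pi$-integrable, so the process does not explode. Write the law of $h(t)$ as $f_t\pi$. By reversibility $f_t\le e^{H(h^0)}$.

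The first estimate uses the method of Davies \cite{Da}. For finitely supported $F$,
\begin{align*}
\mathcal D(e^{N\bar h}F,e^{-N\bar h}F)&=\mathcal D(F,F)-2\kappa_N(\cosh N^{-1}-1)\sum_{h,x}\pi(h)F(h)F(h+\delta_x)\\
&\ge-4N^2\sum_h\pi F^2,
\end{align*}
because $|F(h)F(h+\delta_x)|\le2F^2+(D_xF)^2$. Hence the semigroup killed outside a finite set and conjugated by $e^{\pm N\bar h}$ has norm at most $e^{4N^2t}$ in $L^2(\pi)$. Exhausting $\Z^\Lambda$ and using (H1), we find that $f=f_t$ satisfies, for $t\le T$,
\begin{equation}\label{tail}
f(h)\pi(h)\le\exp\big(cN^2-\tfrac12H(h)-N|\bar h|\big).
\end{equation}
In particular $\E[H(h(t))+\bar h(t)^2]\le cN^2$.

Next, the entropy $\sum\pi f_t\log f_t$ starts from $H(h^0)$ and decreases at the rate $\mathcal D(f_t,\log f_t)\ge4\mathcal D(\sqrt{f_t},\sqrt{f_t})$. It is bounded below by $-\E|\bar h(t)|-\log\sum\pi e^{-|\bar h|}\ge-cN^2$. Therefore
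\begin{equation}\label{ent}
\int_0^T\mathcal I(f_t)\,dt\le c,\qquad\text{where }\mathcal I(f)=N^{-2}\mathcal D(\sqrt f,\sqrt f).
\end{equation}

Finally, for a Lipschitz function $g$ on $\T$ let $g_N(x)=Ng(x/N)$ and
\[
\mathcal N(h,g)=\tfrac12N^{-2}\la h-g_N,\mathcal K^{-1}(h-g_N)\ra.
\]
Under (H3) we let $\mathcal K^{-1}$ vanish on constants, and we add a constant to $g_N$ so that $\bar g_N=\bar h^0$. From \eqref{dir} we get
\begin{equation}\label{J}
-\sum_h\pi f\,L\mathcal N(\cdot,g)=\mathcal J(f,g):=N^{-2}\sum_h\pi\,\la\zeta,Df\ra,\qquad\zeta=h-g_N+e_0\one.
\end{equation}
Here $e_0=\frac12\kappa_N(\mathcal K^{-1})_{00}$ under (H2), and $e_0=\bar g_N-\bar h$ under (H3). In both cases $|e_0|\le1$ wherever $Df_t\ne0$.

The limit of $\mathcal N$ is $\frac12\|u-g\|_{\mathcal H}^2$, where $\|v\|_{\mathcal H}^2=\int v(\kappa-\theta\Delta)^{-1}v$. Let $\mathcal H$ be the corresponding Hilbert space, taken modulo constants under (H3). This leads to the following notion of solution.

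\medskip
\noindent{\bf Definition 1.1.} A function $u$ is a weak solution of \eqref{p1}--\eqref{p2} if
\begin{enumerate}
\item[(D1)] $u\in L^\infty(0,T;W^{1,2}(\T))\cap C([0,T];L^2(\T))$ and $\partial_tu\in L^2(0,T;\mathcal H)$;
\item[(D2)] \eqref{p1} holds in the sense of distributions and \eqref{p2} holds in $L^2(\T)$.
\end{enumerate}

\medskip
For small $\beta$ the function $\sigma$ is convex, of class $C^{1,1}$ and of quadratic growth; see (L4) below. Thus weak solutions are the gradient flows in $\mathcal H$ of $\mathcal E(u)=\int\sigma(\nabla u)$, with the mean held fixed under (H3). By \cite[Chapter III]{B} there is exactly one, and for a.e.\ $t$ it satisfies
\begin{equation}\label{evi}
(\partial_tu,u-v)_{\mathcal H}+\mathcal E(u)-\mathcal E(v)\le0\quad\text{for all }v\in W^{1,2}(\T).
\end{equation}

\subsection{Main results}
\begin{thm}
For each $\gamma\in(0,2]$ there is $\beta_0>0$ with the following property. Let $0<\beta\le\beta_0$, assume (H1) and (H2), and let $u$ be the weak solution of \eqref{p1}--\eqref{p2}. Then for every $T>0$
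\begin{equation}\label{conv}
\lim_{N\to\infty}\ \sup_{0\le t\le T}\E\|u_N(\cdot,t)-u(\cdot,t)\|_{L^2(\T)}^2=0.
\end{equation}
In particular, if $\theta_N=o(N^4)$, the limit moves by the anisotropic mean curvature flow $\partial_tu=\operatorname{div}\sigma'(\nabla u)$.
\end{thm}

\begin{thm}
There is $\beta_0>0$ such that, for $0<\beta\le\beta_0$, (H1) and (H3) imply \eqref{conv} for every $T>0$, where $u$ is the weak solution of $\partial_tu=-\Delta\operatorname{div}\sigma'(\nabla u)$ with $u(\cdot,0)=u_0$.
\end{thm}

The temperature does not depend on $N$. No smoothness of $u_0$ and no initial local equilibrium are required. We prove nothing at low temperature. Nor do we treat evaporation without fast hopping, for which a slope-dependent mobility is expected \cite{Sp}.

Several tools come from earlier work. Lemma 2.2 is a version of the positive expansion and spin-wave integration of Fr\"ohlich and Spencer \cite{FrS}. Their method was extended to shifted lattices in \cite{GS}. Our first smoothing step appears in \cite{BPR}, and our bookkeeping by islands follows \cite{DRS}. The process that connects different values of the zeroth-order coefficient is Eldan's stochastic localization \cite{El}, or equivalently the Polchinski flow. Bauerschmidt and Dagallier \cite{BD} controlled that flow for Ising models by row sums of covariances. The final comparison of distances is the one used in \cite{FS,N}.

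In Section 2 we introduce the approximate problems and estimate their response to an arbitrary external field. In Section 3 we identify $r-\one$ with the gradient of the approximate free energy and pass to the limit.

\section{Approximate Problems}
We begin with some facts that will be used repeatedly. Let $\Pi_\lambda$ denote averaging over the centered square of side $2\lfloor\lambda\rfloor+1$.

\begin{lem}
\begin{enumerate}
\item[(L1)] For $F\in C^2(\R)$ we have $\sup|F'|\le2(\sup|F|\sup|F''|)^{1/2}$.
\item[(L2)] For $v\in\R^\Lambda$ we have $|v-\Pi_\lambda v|\le c\lambda|\nabla v|$, $|v-\bar v|\le cN|\nabla v|$ and $|v-\bar v|_\infty^2\le c\log N\,|\nabla v|^2$.
\item[(L3)] Let $p(n)\propto e^{-(n-b)^2/2}$ be a probability on $\Z$ with mean $m$. For $\phi$ of mean zero let $\mathcal S\phi(n)=p(n)^{-1}\sum_{i>n}\phi(i)p(i)$. Then
\[
\sum p\,\phi F=\sum p\,\mathcal S\phi\,(F(\cdot+1)-F),\qquad\sup|\mathcal S\phi|\le c\sup|\phi|.
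\]
The mean of $k=\mathcal S(\cdot-m)$ is the variance of $p$. Moreover
\[
0<k(n)\le c(1+(b-n)^+),\qquad k(n-1)p(n-1)/p(n)=k(n)+n-m,
\]
and $k$ is bounded away from $0$ when $n-b$ is bounded.
\item[(L4)] The limit \eqref{sig} exists and is convex. Its Legendre transform is
\begin{equation}\label{sigs}
\sigma^*(q)=\lim_{n\to\infty}n^{-2}\log\sum e^{-H(h)+\la q,\nabla h\ra},
\end{equation}
where the sum is over all integer-valued $h$ on an $n\times n$ square, modulo constants. The function $\sigma(p)-\frac\beta2|p|^2$ is bounded, and $\sigma\in C^{1,1}$ if $\beta$ is small.
\end{enumerate}
\end{lem}

(L1) and (L2) are classical. For (L3), sum by parts, and use $\sum_{i>n}=-\sum_{i\le n}$ when $n<b$. The first two sentences of (L4) are the equivalence of fixed and free boundary conditions, for which we refer to \cite[Chapters 4, 6 and 7]{Sh}. Adding integer slopes in \eqref{sigs} shows that $\sigma^*(q)-|q|^2/2\beta$ is periodic, which gives the growth. The Hessian of the expression in \eqref{sigs} is a covariance, and the covariance of a Gaussian on a shifted lattice is smallest when the shift is zero \cite{RS}. At $q=0$ and for small $\beta$ it is at least half the covariance of the real-valued field \cite{FrS,KP}. So $\sigma^*$ is uniformly convex and $\sigma\in C^{1,1}$.

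Let $G$ be any subgraph of $\Lambda$, with vertex set $V$ and Laplacian $\Delta_G$. Distances $d(x,y)$ are measured in $\Lambda$. Assume $\beta\le1/16$ and set
\[
B=I+\beta\Delta_G,\qquad Q_s=-\beta\Delta_G+sB=-(1-s)\beta\Delta_G+sI,\qquad0<s\le1.
\]
The matrix $B$ is symmetric and stochastic, and $\frac12\le B\le1$. Our approximate problems are the probability measures
\[
\mu_{s,b}(h)\propto\exp\big(-\tfrac12\la h,Q_sh\ra+\la b,h\ra\big),\qquad h\in\Z^V,\quad b\in\R^V.
\]
For $s=1$ this is a product of the measures in (L3). Let $m(s,b)$ be the mean, $\Gamma=\partial m/\partial b$ the covariance, and $\Gamma'_{xyz}=\partial\Gamma_{xy}/\partial b_z$ the third cumulant. Since $Q_s$ has nonpositive off-diagonal entries, the FKG inequality holds, and so $\Gamma_{xy}\ge0$. This is our maximum principle.

In the rest of this section the constants do not depend on $\beta$ or $G$. The next lemma says that the partition function
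\[
Z(a)=\sum_{h\in\Z^V}\exp\big(-\tfrac12\la h-a,Q_s(h-a)\ra\big)
\]
hardly notices a vertical translation.

\begin{lem}
For every $J\ge2$ there is $s_1>0$ such that, if $s,\beta\le s_1$, then
\[
Z(a+\vartheta\one)\ge(1-|V|s^J)\,Z(a)\quad\text{for all }G,\ a\in\R^V,\ \vartheta\in\R.
\]
\end{lem}

\begin{proof}
Take $n_0$ large, depending on $J$, and put
\[
n_{j+1}=n_j^{3/2},\quad\ell_j=n_j^{1.1},\quad R_j=n_j^{1.2},\quad p_j=n_j^{-6J-3},\quad v_j=(6J+4)\log n_j.
\]
The $1$-periodization $\varrho_j$ of the centered Gaussian density of variance $v_j$ satisfies $|\varrho_j-1|\le3e^{-2\pi^2v_j}\le p_j$. Hence
\begin{equation}\label{split}
\varrho_j=(1-p_j)+\varrho_j^*,\qquad0\le\varrho_j^*\le2p_j\varrho_j.
\end{equation}
Let $j_*$ be the last index with $n_{j_*}\le s^{-1/4}$. Then $n_{j_*}\ge s^{-1/6}$.

\emph{Step 1: islands and waves.} For $j\ge1$, a $j$-island of a set $S$ is a nonempty $I\subset S$ of diameter at most $n_j$ with $d(I,S\setminus I)>R_j$. Distinct $j$-islands are more than $R_j$ apart. A \emph{history} is a sequence $V\supset S_0\supset\dots\supset S_{j_*}$ in which $S_j$ arises from $S_{j-1}$ by deleting some of its $j$-islands. Fix a history. For each $j$-island $I$ of $S_{j-1}$, deleted or not, choose $x_I\in I$ by a fixed rule. We call the ball of radius $\ell_j$ about $x_I$ a ball of level $j$.

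Let $d_j$ be the graph distance after each ball of level less than $j$ has been collapsed to a point. We claim that
\begin{equation}\label{dist}
d_j\ge\tfrac12d-n_j.
\end{equation}
An optimal route from $x$ to $y$ consists of $d_j(x,y)$ edges and of jumps within distinct balls. Replace each jump of level $i$ by a path of length at most $2\ell_i$. The resulting path has some length $l\ge d(x,y)$, and it meets at most $1+2l/R_i$ balls of level $i$. Thus
\[
l\le d_j(x,y)+\sum_{i<j}2\ell_i(1+2l/R_i)\le d_j(x,y)+n_j+l/2,
\]
which gives \eqref{dist}.

For a $j$-island $I$ define
\[
\chi_I(x)=\min\Big\{1,\frac{\log^+\big(\ell_j/4d_j(x,x_I)\big)}{\log(\ell_j/4n_j)}\Big\}.
\]
This function equals $1$ on $I$ and is constant on each ball of lower level. By \eqref{dist} it vanishes where $d(x,x_I)\ge3\ell_j/4$, and its gradient at $x$ is at most $c/[(n_j+d(x,x_I))\log n_j]$. Since the dimension is two, $|\nabla\chi_I|^2\le c/\log n_j$.

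The gradients of the functions $\chi_I$ of all levels have disjoint supports. Within one level the functions themselves have disjoint supports. So for $\chi=\sum_{j,I}t_{j,I}\sqrt{v_j}\,\chi_I$ and small $s_1$,
\[
\la\chi,Q_s\chi\ra\le\Big(cJ\beta+cs\sum_{j\le j_*}v_j\ell_j^2\Big)\sum t_{j,I}^2\le\frac12\sum t_{j,I}^2.
\]
By duality, $\sum v_j\chi_I\otimes\chi_I\le\frac12Q_s^{-1}$. We may also assume $Q_s\le8\beta+s\le1/2v_0$. Consequently
\begin{equation}\label{adm}
v_0\,\mathrm{Id}+\sum_{j,I}v_j\,\chi_I\otimes\chi_I\le Q_s^{-1}.
\end{equation}

\emph{Step 2: the expansion.} Up to a constant factor, $Z(a+\vartheta\one)$ is the expectation of $\prod_x\varrho_0(\phi_x+a_x+\vartheta)$, where $\phi$ is centered Gaussian with covariance $Q_s^{-1}-v_0\,\mathrm{Id}$. We write it inductively as a sum, over the partial histories $(S_0,\dots,S_j)$, of terms
\begin{equation}\label{term}
E\Big[U(\phi)\prod_PW_P(\phi+\vartheta\one)\Big].
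\end{equation}
Here the sets $P$ partition $S_j$ and have diameter at most $n_j$. The function $W_P\ge0$ depends on $\phi|_P$ only and is unchanged by adding $\one$. The function $U\ge0$ is a product of factors, each depending only on the differences of $\phi$ within one ball of level at most $j$. The covariance of $\phi$ is $Q_s^{-1}$ minus the terms of level at most $j$ on the left of \eqref{adm}. None of these objects depends on $\vartheta$.

For $j=0$ we insert \eqref{split} at each site and let $S_0$ be the set where $\varrho_0^*$ is chosen. Now take a term of level $j-1$. By \eqref{adm} we may write $\phi=\phi'+\sum_I\xi_I\chi_I$, where $I$ runs over the $j$-islands of $S_{j-1}$ and the $\xi_I$ are independent Gaussians of variance $v_j$, independent of $\phi'$. The variable $\xi_I$ enters only the product $W_I$ of those $W_P$ with $P\subset I$. Integrating it replaces $W_I(\phi)$ by
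\[
\int_0^1W_I(\phi+y\one)\varrho_j(y)\,dy=(1-p_j)\int_0^1W_I(\phi+y\one)\,dy+\int_0^1W_I(\phi+y\one)\varrho_j^*(y)\,dy.
\]
The first summand is unchanged by adding any constant to $\phi$. When it is chosen, we put it into $U$ and delete $I$. When the second is chosen, we keep $I$ as a part of the new partition. This completes the induction.

\emph{Step 3: most terms end with the empty set.} Take $\vartheta=0$ and divide the terms by their sum to get a probability on histories. Mark the pair $(0,x)$ if $x\in S_0$, and mark $(j,x_I)$ if the $j$-island $I$ is kept. By \eqref{split}, applied level by level, all pairs of a given set $A$ are marked with probability at most $\prod_{(j,x)\in A}2p_j$. Call this product the weight of $A$.

Let $\mathcal W_0(x)$ consist of the single set $\{(0,x)\}$. Let $\mathcal W_j(x)$ consist of the sets $\{(j,y)\}$ with $d(x,y)\le n_j$, and of the unions $A\cup A'$ with $A\in\mathcal W_{j-1}(x)$, $A'\in\mathcal W_{j-1}(y)$ and $n_j/2<d(x,y)\le2R_j$. All sites occurring in $\mathcal W_j(x)$ are within $3R_j$ of $x$, so these unions are disjoint.

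If $x\in S_j$, then either $S_{j-1}$ contains a point $y$ with $n_j/2<d(x,y)\le2R_j$, or $x$ lies in a $j$-island that was kept. By induction, some member of $\mathcal W_j(x)$ is fully marked. The largest total weight $q_j$ of a family $\mathcal W_j(x)$ satisfies
\[
q_0=2p_0,\qquad q_j\le cn_j^2p_j+cR_j^2q_{j-1}^2.
\]
It follows that $q_j\le n_j^{-6J}$. Thus $S_{j_*}=\emptyset$ with probability at least $1-|V|s^J$. The terms \eqref{term} with $S_{j_*}=\emptyset$ do not depend on $\vartheta$, and the others are nonnegative. The lemma follows.
\end{proof}

Direct differentiation gives $\partial_sm+\frac12\sum B_{yz}\partial_{b_y}\partial_{b_z}m+\Gamma Bm=0$. Therefore, if $b_s$ is a continuous semimartingale with quadratic variation $B\,ds$, then $m_s=m(s,b_s)$ and $\Gamma_s=\Gamma(s,b_s)$ satisfy
\begin{equation}\label{ito}
dm_s=\Gamma_s(db_s-Bm_s\,ds),\qquad d\Gamma_s=-\Gamma_sB\Gamma_s\,ds+\Gamma_s'(db_s-Bm_s\,ds).
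\end{equation}

\begin{prop}
For every $\alpha\ge1$ there are $s_0,\beta_0>0$ such that the following hold for $\beta\le\beta_0$ and all $G$, $b$, $x$ and $s\in(0,1]$:
\begin{enumerate}
\item[(C1)] $\sum_y\Gamma_{xy}\le2/s$;
\item[(C2)] $\Gamma_{xy}\le3s^{-1}e^{-s^4d(x,y)/5}$ and $\sum_{y,z}|\Gamma'_{xyz}|\le cs^{-18}$;
\item[(C3)] $|s\sum_y\Gamma_{xy}-1|\le s^\alpha$ if $s\le s_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $N$ and let $M(s)$ be the supremum of $s\sum_y\Gamma_{xy}$ over $G$, $b$ and $x$. The function $a\mapsto\Gamma(s,Q_sa)$ is $\Z^V$-periodic, so $M$ is finite and continuous.

\emph{Step 1: if $s\ge100\beta$, then $M(s)\le3/2$.} By Poisson summation, the conditional variance of $h_x$ given the other heights is at most $v=1.01/s$, whatever the field. So $v\beta\sum_{z\sim x}h_z$ minus the conditional mean of $h_x$ is an increasing function. The FKG inequality gives $\Gamma_{xy}\le v\delta_{xy}+v\beta\sum_{z\sim x}\Gamma_{zy}$. Now sum over $y$.

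\emph{Step 2: if $M\le2$ on $[s,1]$, then (C2) holds at $s$.} Let $\rho=s^4/5$ and, for $t\in[s,1]$, let
\[
\eta(t)=\sup_{b,x}\sum_y\Gamma_{xy}(t,b)\big(e^{\rho d(x,y)}-1\big).
\]
Run the equation $db_r=Bm_r\,dr+B^{1/2}dW_r$ from $b_t=b$. By \eqref{ito}, $\Gamma(t,b)=E\Gamma_1+\int_t^1E[\Gamma_rB\Gamma_r]\,dr$. As $\Gamma_1$ is diagonal, the triangle inequality for $d$ gives
\[
\eta(t)\le\int_t^1\big[(2/r+\eta(r))^2(1+2\rho)-4/r^2\big]\,dr.
\]
While $\eta(r)\le1/r$, the integrand is at most $5\eta/r+18\rho/r^2$, and Gronwall's inequality bounds the integral by $\frac92\rho t^{-5}<1/t$. By continuity of the integral, $\eta(s)\le1/s$. This is the first half of (C2).

Since $\Gamma\le2/s$ as an operator for every $b$, the centered heights are sub-Gaussian with variance proxy $2/s$. So their fourth cumulants are at most $cs^{-2}$. Applying (L1) to $b_z\mapsto\Gamma_{xy}$ and using the symmetry of $\Gamma'$, we get $|\Gamma'_{xyz}|\le cs^{-3/2}e^{-\rho(d(x,y)+d(x,z))/4}$. Summation gives the second half.

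\emph{Step 3: if $M\le2$ on $[s,1]$ and $s\le s_0$, then (C3) holds at $s$.} Write $b=Q_sa$ and $\phi=h-a$, and let $F^G(a)=m(s,Q_sa)-a$ be the mean of $\phi$. This function is periodic and vanishes at $0$. Its Jacobian $\Gamma Q_s-I$ has absolute row sums at most $3/s$. Hence $E\phi_y^2\le cs^{-2}$ for every graph. Moreover,
\begin{equation}\label{resp}
\frac{d}{d\vartheta}F^G_x(a+\vartheta\one)=s\sum_y\Gamma_{xy}-1,\qquad\Big|\frac{d^2}{d\vartheta^2}F_x^G(a+\vartheta\one)\Big|\le cs^{-16}.
\end{equation}

Let $G'$ arise from $G$ by deleting the edges that leave the ball of radius $s^{-5}$ about $x$, and put $\beta'=(1-s)\beta$. Deleting an edge $e$ multiplies the weight of $\phi$ by $e^{\beta'(\nabla_e\phi)^2/2}=Ee^{\xi_e\nabla_e\phi}$, where $\xi_e$ is centered Gaussian of variance $\beta'$. So the law of $\phi$ on $G'$ is a mixture of its laws on $G$ with extra fields $\pm\xi_e$ at the ends of the deleted edges. In this mixture, $\xi_e$ given $\phi$ has mean $\beta'\nabla_e\phi$ and variance $\beta'$, so that $E|\xi_e|\le c/s$. By (C2),
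\begin{equation}\label{cut}
|F_x^G(a)-F_x^{G'}(a)|\le cs^{-7}e^{-1/(5s)}\quad\text{for all }a.
\end{equation}

Now work on the component of $x$ in $G'$, which has at most $cs^{-10}$ vertices. Let $\Psi(a)=\log Z(a+\vartheta\one)-\log Z(a)$. Lemma 2.2 gives $|\Psi|\le cs^{J-10}$. The Hessian of $\log Z$ is $Q_s\Gamma Q_s-Q_s$, of norm at most $c/s$. By (L1), $|\partial\Psi|_\infty\le cs^{(J-11)/2}$. Since $\partial\log Z=Q_sF^{G'}$, the maximum principle for $Q_s$ yields
\[
|F_x^{G'}(a+\vartheta\one)-F^{G'}_x(a)|\le s^{-1}|\partial\Psi|_\infty\le cs^{(J-13)/2}.
\]
By \eqref{cut} the same bound holds for $G$. Then \eqref{resp} and (L1) give $|s\sum_y\Gamma_{xy}-1|\le cs^{(J-45)/4}$. Taking $J=4\alpha+49$, then $s_0\le\min\{s_1,\frac12\}$ small, and $\beta_0=s_0/100$, we obtain (C3).

Steps 1 and 3 show that $M\le2$ on $[s,1]$ implies $M(s)\le3/2$. By continuity, $M\le2$ on $(0,1]$, and the proposition follows.
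\end{proof}

\section{Proof of Theorems 1.1 and 1.2}
Both theorems follow from a lower bound for $\mathcal J(f,g)$, which we reach through a sequence of propositions. From now on $G=\Lambda$ and $N$ is large. We set $\tau=N^{-\varepsilon}$ and write $X\prec Y$ if $|X|\le cN^{K\varepsilon}Y$ with an absolute constant $K$. Finitely many exponents $K$ occur below, and none depends on $\alpha$. Fix $\varepsilon>0$ so that $K\varepsilon<\gamma/8$ for all of them. Then choose $\beta_0$ so that (L4) holds and Proposition 2.1 holds with $\alpha=10/\varepsilon$.

Let $\xi$ be centered Gaussian with covariance $(\tau B)^{-1}$. For $\varphi,a\in\R^\Lambda$ define
\[
H_\tau(\varphi)=-\log\sum_h\pi(h)e^{-\frac\tau2\la h-\varphi,B(h-\varphi)\ra},\qquad\mathcal F(a)=EH_\tau(a+\xi)-\frac{N^2}2.
\]
For a smooth vector field $q$ on $\T$ let $q_N(x)=q(x/N)$.

\begin{prop}
\begin{enumerate}
\item[(F1)] $-N^{-10}\le\partial^2H_\tau\le\tau$, $|\la\one,\partial H_\tau\ra|\le N^{-8}$, and $H_\tau\ge-cN^2$.
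\item[(F2)] $\mathcal F(a)\ge\la q_N,\nabla a\ra-N^2\int\sigma^*(q)-o(N^2)$, uniformly in $a$.
\item[(F3)] If $g$ is continuous and piecewise affine, then $\mathcal F(g_N)\le N^2\mathcal E(g)+o(N^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
With $m$ and $\Gamma$ evaluated at $(\tau,\tau B\varphi)$ we have
\begin{equation}\label{grad}
\partial H_\tau=\tau B(\varphi-m),\qquad\partial^2H_\tau=\tau B-\tau^2B\Gamma B.
\end{equation}
The matrix $\Gamma$ is symmetric with nonnegative entries, so (C3) gives $\tau\Gamma\le1+N^{-10}$ as an operator. Since $B^2\le B$, the bounds on the Hessian follow. The function $\vartheta\mapsto H_\tau(\varphi+\vartheta\one)$ has period one, and by (C3) its second derivative is at most $N^{-8}$ in modulus. So is its first derivative. The lower bound on $H_\tau$ follows from $\la v,Bv\ra\ge N^2\bar v^2$ and the bound on the mass of $\pi$.

For (F2), let $\mathcal R_v$ be the density of the law of $\xi+v$ with respect to that of $\xi$. Then $-\mathcal F(a)=E\log\sum_h\pi(h)\mathcal R_{h-a}(\xi)$. Let $v=\nabla^*q_N$, so that $\bar v=0$ and $|v|\le c$. Insert the factor $e^{\la v,\xi\ra-|\bar\xi|}$ and apply Jensen's inequality:
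\begin{align*}
-\mathcal F(a)&\le E|\bar\xi|+\log\sum_h\pi(h)Ee^{\la v,\xi+h-a\ra-|\bar\xi+\bar h-\bar a|}\\
&\le c/\tau-\la q_N,\nabla a\ra+\log\sum_{h\in\Z^\Lambda/\Z\one}\pi(h)e^{\la q_N,\nabla h\ra}.
\end{align*}
Cut $\Lambda$ into $n\times n$ squares and $O(nN)$ remaining sites, and join these pieces by a tree. Sum over the gradients on the edges of the tree, and bound the weights of the other edges between pieces by their maxima. This costs $c(N^2/n+nN)$ in the logarithm. Letting $N\to\infty$ and then $n\to\infty$, we obtain (F2) from \eqref{sigs}.

For (F3), let $A$ be the set of $h$ that equal $\lfloor g_N\rfloor$ on a grid of mesh $n$, and on those cells of the grid that are incomplete or on which $g_N$ is not affine. Under $\pi(\cdot\,|A)$ the mean of $|h-g_N|^2$ is at most $c_nN^2$. Restricting the sum in $H_\tau$ to $A$ and using Jensen's inequality, we get
\[
\mathcal F(g_N)\le-\log\pi(A)+\tau c_nN^2.
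\]
The number $\pi(A)$ factorizes over the cells. In an affine cell the boundary values differ from those in \eqref{sig} by an integer and a bounded function. The mean energy of a cell is $O(n^2)$, so by the Jensen and Cauchy--Schwarz inequalities this changes the logarithm of its partition function by $O(n^{3/2})$. Again let $N\to\infty$ and then $n\to\infty$.
\end{proof}

Next we couple the surface with the approximate problems. Let $f\pi$ be a probability measure, with $f$ bounded and satisfying \eqref{tail}. Under (H3) we assume that it is carried by $\{\bar h=\bar h^0\}$. Let $\Q$ be the product of $\pi$ with the law of a Brownian motion $W$ in $\R^\Lambda$, and let $\E$ be the expectation for $f\Q$. Set
\[
b_s=sBh+B^{1/2}W_s\quad(\tau\le s\le1),\qquad\varphi=(\tau B)^{-1}b_\tau=h+\xi.
\]
Here $\xi$ is independent of $h$ and has the law used above. Let $\mathcal G_s$ be the filtration of the path $b$. By Bayes' formula, the conditional law of $h$ under $\Q$ given $\mathcal G_s$ is $\mu_{s,b_s}$. In particular, under $\Q$ the path is a diffusion with drift $Bm(s,b_s)$, and $\varphi$ has density proportional to $e^{-H_\tau}$.

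We regard random variables as functions of $h$ and the path. Shifts of $h$, and the operators $D_x$, act with the path held fixed. Let $k_x$ be the function $k$ of (L3) with $n=h_x$ and $b=(b_1)_x$, and let $z_x=1+|h_x-(b_1)_x|$. Products of vectors are taken site by site.

Suppose that $X_s$ is bounded and $\mathcal G_s$-measurable, and extend it to $[s,1]$ by
\begin{equation}\label{ode}
\dot X_r=B\Gamma_rX_r.
\end{equation}
By (C1), $|X_r|_\infty\le\tau^{-2}|X_s|_\infty$. By \eqref{ito}, $\la X_r,h-m_r\ra$ is a martingale when $h$ is given. Together with (L3) this yields
\begin{equation}\label{key}
\E\la X_s,h-m_s\ra=\E\la X_1,h-m_1\ra=\Q\la X_1k,Df\ra.
\end{equation}

Let $\mathcal T$ be the event on which $|\nabla h|+|\bar h|\le C_1N$, $|W_1|\le2N$ and $|\xi|_\infty\le N^\varepsilon$, where $C_1$ is a large constant. On $\mathcal T$ we have
\begin{equation}\label{typ}
|z|\le cN,\qquad\sum_xk_x\ge c_1N^2,\qquad|h|\le cN^2,\qquad|h|_\infty\le cN\log N,
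\end{equation}
for some $c_1>0$. Indeed $h-b_1=-\beta\Delta h-B^{1/2}W_1$, so $|z|\le cN$ and $z_x\le c$ at half of the sites at least. The rest follows from (L2) and (L3).

Let $w_0(h)$ be $\sqrt{f(h)}$ under (H2), and the average of $\sqrt{f(h+\delta_x)}$ over $x$ under (H3). Put
\[
\omega_x=\sqrt{f(h+\delta_x)}-w_0,\qquad w=(w_0-|\omega|_\infty)^+.
\]
Then $w^2\le f(h+\delta_x)$ for every $x$. By \eqref{dir} and (L2), with $\mathcal I=\mathcal I(f)$,
\begin{equation}\label{om}
\Q|\omega|^2\le c\mathcal I,\qquad\Q|\nabla\omega|^2\le N^{-\gamma}\mathcal I,\qquad\Q|\omega|_\infty^2\le cN^{-\gamma}(\log N)\,\mathcal I.
\end{equation}

\begin{prop}
\begin{enumerate}
\item[(E1)] If $Z\in\R^\Lambda$, with $\bar Z=0$ in the case (H3), then
\[
|\la Z,Df\ra|\le2w|\la Z,\omega\ra|+3|Z||\omega||\omega|_\infty.
\]
\item[(E2)] $\Q[w^21_{\mathcal T}Y]\le c\,\E\max_xY(h-\delta_x)$ for every $Y\ge0$.
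\item[(E3)] $\Q[w^21_{\{k_x>R\}}]\le ce^{-R/c}$ for $R\ge0$.
\item[(E4)] $|\mathcal J(f,g)|\le c(1+\sup|g|)(1+\mathcal I^{1/2}+N^{-\gamma/3}\mathcal I)$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\la Z,Df\ra=\sum Z_x\omega_x(2w_0+\omega_x)$, which gives (E1). The product form of $\mu_{1,b}$ gives
\begin{equation}\label{shift}
\Q[f(h+\delta_x)Y(h)]=\E\big[e^{h_x-(b_1)_x-1/2}\,Y(h-\delta_x)\big].
\end{equation}
On $\mathcal T$ we have $w^2\le2N^{-2}\sum_x1_{\{z_x\le c\}}f(h+\delta_x)$, and (E2) follows. By (L3), $k_x>R$ forces $(b_1)_x-h_x\ge R/c-c$ once $R$ is large, so \eqref{shift} gives (E3) for such $R$.

The surfaces $h$ excluded from $\mathcal T$ have exponentially small mass and moments for the measures $f\pi$ and $f(\cdot+\delta_x)\pi$. This follows from \eqref{tail} and $r_x\le ce^{H/8}$, if $C_1$ is large. Since the conditions on $W$ in $\mathcal T$ have Wiener probability close to one, (E2) shows that $\Q w^2\le c$. This completes (E3). Now (E4) follows from (E1), \eqref{typ} and \eqref{om}.
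\end{proof}

In the next three propositions we assume that $\mathcal I(f)$ is bounded independently of $N$. Then $\Q f(h+\delta_x)\le c$, and the complement of $\mathcal T$ contributes less than any power of $N$ to the integrals below, whose integrands grow polynomially. We therefore make all pointwise estimates on $\mathcal T$.

Call a random vector $\Phi$ \emph{tame} if $|\Phi_x|\le z_x$ and $|D_x\sum_y\Phi_y|\le z_x$ for all $x$. If $X$ depends only on the path and $|X|_\infty\le M$, then $Xk/(cM)$ is tame. Define
\[
\nu[\Phi]=\frac{\sum_x\Phi_x}{\max\{\sum_xk_x,c_1N^2\}},\qquad\Xi=\sum_x\big(h^0_x-m_x(1,b_1)\big).
\]

\begin{prop}
If $\Phi$ is tame, then $\Q\la\Phi,Df\ra\prec N$. Under (H3) we also have
\begin{equation}\label{xi}
\Q\big[\nu[\Phi]\la k,Df\ra\big]=\E\big[\nu[\Phi]\,\Xi\big]+O(1),\qquad\E\,\Xi^2\prec N^2.
\end{equation}
\end{prop}

\begin{proof}
Under (H2) the assertion follows from (E1), \eqref{typ} and \eqref{om}. Assume (H3) and write $\nu=\nu[\Phi]$. Let $Y$ be a function of the path with $|Y|\le cN$ on $\mathcal T$. Summing by parts and using (L3), we find
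\[
\Q[Y\nu\la k,Df\ra]=\E[Y\nu\,\Xi]-\E\Big[Y\sum_x\big(k_x+h_x-m_x(1,b_1)\big)\big(\nu(h)-\nu(h-\delta_x)\big)\Big].
\]
On $\mathcal T$ we have $|\nu|\le c$ and $|\nu(h)-\nu(h-\delta_x)|\le cz_x/N^2$, so the last sum is bounded. With $Y=1$ this is the first half of \eqref{xi}.

The vector $\Phi-\nu k$ has mean zero and norm at most $cN$ on $\mathcal T$. Applying (E1), (E2) and \eqref{om} to it, with $\gamma=2$, we arrive at
\begin{equation}\label{star}
\Q[Y\la\Phi,Df\ra]=\E[Y\nu\,\Xi]+O\big(N(\E Y^2)^{1/2}+N\log N\big).
\end{equation}
It remains to estimate $\Xi$, since then the case $Y=1$ gives the first assertion.

Take $Y=\Xi/N$, a function of $b_1$ with $|\partial Y|_\infty\le2/N$. Let $X$ solve \eqref{ode} with $X_\tau=\one$. The entries of $B\Gamma$ are nonnegative, so those of $X_1$ lie in $[1,\tau^{-2}]$. Let $\tilde f(b)$ be the mean of $f$ under $\mu_{1,b}$, and let $\Psi(b)=\Q[\tilde f(b_1)Y\,|\,b_\tau=b]$. Since \eqref{ode} is the linearization of the diffusion,
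\[
\la\one,\partial\Psi(b)\ra=\Q\big[\la X_1,\partial(\tilde fY)(b_1)\ra\,\big|\,b_\tau=b\big].
\]
Integrate this against the law of $b_\tau$ under $\Q$ and integrate by parts on the left. As $\partial\tilde f$ is the mean of $f\,(h-m_1)$, we obtain
\[
\tau^{-1}\E[Y\la\one,\partial H_\tau(\varphi)\ra]=\Q[Y\la X_1k,Df\ra]+\E\la X_1,\partial Y\ra.
\]
By (F1), it follows that $\Q[Y\la X_1k,Df\ra]\prec N$. Now apply \eqref{star} to $X_1k$. Because $\nu[X_1k]\ge1$ on $\mathcal T$, we get $N\E Y^2\prec N+N(\E Y^2)^{1/2}$. Hence $\E Y^2\prec1$.
\end{proof}

We can now identify the drift. The idea is that $X_1k$ in \eqref{key} is a microscopic flow whose local average is the macroscopic displacement.

\begin{prop}
For every Lipschitz function $g$,
\[
\mathcal J(f,g)=N^{-2}\E\la h-g_N,\partial H_\tau(h+\xi)\ra+o(1).
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\psi=\Pi_{\tau^{-1/4}}\varphi-g_N$ if this vector satisfies $|\psi|_\infty+|\nabla\psi|\le N^{1+2\varepsilon}$, and let $\psi=0$ otherwise. The first alternative holds on $\mathcal T$. By (L2) and the bound on the covariance of $\xi$,
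\[
\E|h-g_N-\psi|^2\le c\tau^{-1/2}N^2.
\]
By (F1), $|\partial H_\tau|^2\le2\tau(H_\tau+cN^2)$. Also $\E H_\tau(\varphi)\le\E H(h)+N^2/2$. Hence \eqref{grad} gives $\tau\E|h-m_\tau|^2\le cN^2$. Let $X$ solve \eqref{ode} with $X_\tau=\tau B\psi$, so that $|X_s|_\infty\prec N$. Since $\xi$ is centered and independent of $h$, we deduce from \eqref{grad} and \eqref{key} that
\begin{align}
\E\la h-g_N,\partial H_\tau(\varphi)\ra&=\E\la h-g_N,\tau B(h-m_\tau)\ra\nonumber\\
&=\Q\la X_1k,Df\ra+O(\tau^{1/4}N^2).\label{s1}
\end{align}

\emph{Step 2.} Let $\lambda=N^{\gamma/4}$, $\Pi=\Pi_\lambda$ and $Y_s=\Gamma_sX_s$. We claim that
\begin{equation}\label{s2}
\E|\Pi(Y_1-\psi)|^2\prec N^4/\lambda.
\end{equation}
By (C2) and (C3), $|Y_\tau-\psi|\prec N^{-10}|\psi|+|\nabla\psi|\prec N$.

Put $\Sigma_s=\E[h-m_s\,|\,\mathcal G_s]$. Apply \eqref{key} with initial vector $\operatorname{sign}\Sigma_s$, and then Proposition 3.3. This gives $\E|\Sigma_s|_1\prec N$. In the filtration $\mathcal G_s$ we have $db_s-Bm_s\,ds=B\Sigma_s\,ds+B^{1/2}d\hat W_s$, with $\hat W$ a Brownian motion for $f\Q$. So \eqref{ito} and \eqref{ode} yield
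\[
d(Y_s)_x=\sum_{y,y'}\Gamma'_{xyy'}(X_s)_y\,\big(B\Sigma_s\,ds+B^{1/2}d\hat W_s\big)_{y'}.
\]
By (C2), the symmetric matrix $\sum_y\Gamma'_{xyy'}(X_s)_y$ has absolute row sums $\prec N$. The drift therefore has expected $\ell^1$ norm $\prec N^2$. The rows of $\Pi$ have norm at most $c/\lambda$, so each coordinate of the martingale part of $\Pi Y$ has variance $\prec N^2/\lambda^2$. Altogether $\E|\Pi(Y_1-Y_\tau)|_1\prec N^3/\lambda$. Since $|Y_s|_\infty\prec N$, we obtain \eqref{s2}.

\emph{Step 3.} Let $k'_x=\min\{k_x,\sqrt\lambda\}$ and $R=|\Pi(X_1k'-\psi)|$. We claim that
\begin{equation}\label{s3}
\E R^2+\Q[w^2R^2]\prec N^4/\lambda.
\end{equation}
Let $\hat k_x$ be $k'_x$ minus its mean under $\mu_{1,b_1}$. By (L3), that mean equals $(\Gamma_1)_{xx}$ up to an error smaller than any power of $N$. In view of \eqref{s2}, we must estimate
\[
|\Pi(X_1\hat k)|^2=\sum_{x,y}(\Pi^2)_{xy}(X_1\hat k)_x(X_1\hat k)_y.
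\]
The terms with $x=y$ add up to $\prec N^4/\lambda$. By (L3), the expectation of the others is $\Q\la\Phi,Df\ra$, where
\[
\Phi_x=(X_1)_x\,\mathcal S\hat k_x\sum_{y\ne x}(\Pi^2)_{xy}(X_1\hat k)_y.
\]
This is a tame vector times a constant $\prec N^2\lambda$. Proposition 3.3 gives $\Q\la\Phi,Df\ra\prec N^3\lambda\le N^4/\lambda$, and the bound on $\E R^2$ follows. Changing one height changes $R$ by $\prec N$, so (E2) completes the proof of \eqref{s3}.

\emph{Step 4.} Let $\nu=0$ under (H2) and $\nu=\nu[X_1k]$ under (H3). In the latter case $\bar\psi\prec1$ wherever $f$ or $Df$ is nonzero. Also $|k-k'|_1\le|k|^2/\sqrt\lambda$. Since $\Pi$ preserves sums, it follows that
\begin{equation}\label{nu}
N^2\nu^2\prec R^2+N^4/\lambda.
\end{equation}
By \eqref{xi}, \eqref{s3} and \eqref{nu},
\begin{equation}\label{s4}
\Q[\nu\la k,Df\ra]\prec N^2\lambda^{-1/2}.
\end{equation}

Now let $Z=X_1k-\nu k-\zeta$, with $\zeta$ as in \eqref{J}. On $\mathcal T$ we have $|Z|\prec N^2$ and $|\zeta-\psi|\prec N$, and $\bar Z=0$ in the case (H3). By (E3) we may replace $k$ by $k'$ under the measure $w^2\Q$. Hence \eqref{s3} and \eqref{nu} give $\Q[w^2|\Pi Z|^2]\prec N^4/\lambda$. By (L2),
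\[
|\la Z,\omega\ra|\le|\Pi Z||\omega|+c\lambda|Z||\nabla\omega|.
\]
We conclude from (E1) and \eqref{om} that
\begin{equation}\label{s5}
\Q\la Z,Df\ra\prec N^2\big(\lambda^{-1/2}+\lambda N^{-\gamma/2}\big)\prec N^{2-\gamma/8}.
\end{equation}
By the choice of $\varepsilon$, both \eqref{s4} and \eqref{s5} are $o(N^2)$. Since $\Q\la\zeta,Df\ra=N^2\mathcal J(f,g)$, the proposition follows from \eqref{s1}.
\end{proof}

\begin{prop}
For every Lipschitz function $g$ and every smooth vector field $q$,
\[
\mathcal J(f,g)\ge N^{-2}\E\la q_N,\nabla h\ra-\int\sigma^*(q)-\mathcal E(g)-o(1).
\]
\end{prop}

\begin{proof}
The lower bound on the Hessian in (F1) gives
\[
\E\la h-g_N,\partial H_\tau(h+\xi)\ra\ge\E\mathcal F(h)-\mathcal F(g_N)-N^{-10}\E|h-g_N|^2.
\]
For piecewise affine $g$ the assertion now follows from Proposition 3.4, (F2) and (F3). A Lipschitz function $g$ is a limit of piecewise affine functions $g'$, both uniformly and in $W^{1,2}$. By (E1) and \eqref{om}, $|\mathcal J(f,g)-\mathcal J(f,g')|\le c\sup|g-g'|$. This gives the general case.
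\end{proof}

\begin{proof}[Proof of Theorems 1.1 and 1.2]
Let $g$ and $q$ be smooth on $\T\times[0,T]$, and set
\[
j_N(t)=\mathcal J(f_t,g(t))-N^{-2}\E\la q_N(t),\nabla h(t)\ra+\int\sigma^*(q(t))+\mathcal E(g(t)).
\]
Fix $\delta>0$. By (E4), $j_N+\delta\mathcal I(f_t)\ge-c_\delta+\frac\delta2\mathcal I(f_t)$ for large $N$. For each $t$, the lower limit of the left side is nonnegative. Indeed, along a subsequence on which it is bounded above, $\mathcal I(f_t)$ is bounded and Proposition 3.5 applies. Let $t_N\to t_*$ in $[0,T]$. Using Fatou's lemma and \eqref{ent}, and then letting $\delta\to0$, we get
\begin{equation}\label{fat}
\liminf_{N\to\infty}\int_0^{t_N}j_N(t)\,dt\ge0.
\end{equation}

By \eqref{tail}, the functions $\E u_N$ converge weakly along a subsequence to some $v\in L^\infty(0,T;W^{1,2}(\T))$. Dynkin's formula and \eqref{J} give
\[
\E\mathcal N(h(t_N),g(t_N))=\mathcal N(h^0,g(0))+\int_0^{t_N}\Big[N^{-2}\la\partial_tg_N,\mathcal K^{-1}(g_N-\E h)\ra-\mathcal J(f_t,g)\Big]dt.
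\]
The Fourier multipliers of $N^2\mathcal K^{-1}$ are uniformly bounded, and at each frequency they converge to those of $(\kappa-\theta\Delta)^{-1}$. High frequencies are controlled by $\E H\le cN^2$. Thus $\E\mathcal N(h(t),g(t))=\frac12\E\|u_N(t)-g(t)\|_{\mathcal H}^2+o(1)$ uniformly in $t$.

We pass to the limit with the help of \eqref{fat}, and then optimize in $q$. The supremum of $\int_0^{t_*}\!\int[q\cdot\nabla v-\sigma^*(q)]$ over smooth $q$ is $\int_0^{t_*}\mathcal E(v)\,dt$. The result is
\[
\limsup\frac12\E\|u_N(t_N)-g(t_N)\|_{\mathcal H}^2\le\frac12\|u_0-g(0)\|_{\mathcal H}^2+\int_0^{t_*}\big[(\partial_tg,g-v)_{\mathcal H}+\mathcal E(g)-\mathcal E(v)\big]dt.
\]
Let $g$ tend to the weak solution $u$ in $W^{1,2}(0,T;\mathcal H)\cap L^2(0,T;W^{1,2}(\T))$. By \eqref{evi}, the limit of the right side is at most $0$. The argument applies to every subsequence and every choice of $t_N$, so
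\[
\sup_{t\le T}\E\|u_N(t)-u(t)\|_{\mathcal H}^2\to0.
\]

Under (H2) this gives mean-square convergence of each Fourier coefficient, uniformly in $t$. The energy bound controls the high frequencies, and \eqref{conv} follows. This proves Theorem 1.1. Under (H3) the same reasoning covers the nonzero frequencies. The means of $u_N$ and $u$ are conserved, and they agree in the limit by (H1). This proves Theorem 1.2.
\end{proof}

\end{document}
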